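\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{Notation}[thm]{Notation}
\numberwithin{equation}{section}

\def\CO{\mathcal{O}}
\def\CN{\mathcal{N}}
\def\fn{\mathfrak{n}}
\def\HH{\mathrm{HH}}
\def\Aut{\mathrm{Aut}}
\def\Br{\mathrm{Br}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}
\def\GL{\mathrm{GL}}
\def\Ind{\mathrm{Ind}}
\def\Tr{\mathrm{Tr}}
\def\tr{\mathrm{tr}}
\def\res{\mathrm{res}}
\def\op{\mathrm{op}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}

\begin{document}

\title[Lifting of equivalences]{Lifting of equivalences between blocks with elementary abelian defect groups}
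\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kessar and Linckelmann proved that Morita equivalences and stable equivalences of Morita type between blocks lift from characteristic $p$ to the Witt vectors, provided that they have an endopermutation source. For odd $p$ and elementary abelian defect groups we remove the hypothesis on the source, and we include derived equivalences: over an algebraically closed field, every such equivalence lifts after a twist by an element of the identity component of the automorphism group. In particular, the Morita equivalence class of such a block in characteristic $p$ determines its class in characteristic zero, and a derived equivalence in characteristic $p$ yields a perfect isometry preserving $p$-rationality. The proof characterises the $p$-adic block algebra among all lifts of its reduction.
\end{abstract}

\maketitle

\section{Introduction}

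Let $p$ be an odd prime, $k$ an algebraically closed field of characteristic $p$, and $W=W(k)$ its ring of Witt vectors. A block of a finite group $G$ is a primitive idempotent $b$ of $Z(WG)$, and we write $kGb$ for $k\otimes_W WGb$. For a finite-dimensional $k$-algebra $A$ we denote by $\Aut^0(A)$ the identity component of its automorphism group, taken with the reduced structure.

An equivalence between two blocks over $W$ reduces to one over $k$. The converse matters because ordinary characters are only visible in characteristic zero. For instance, Kessar and Linckelmann \cite[Theorem 1.6]{KL} showed that equivalences over $W$ give Galois equivariant character bijections. They also proved in \cite[Theorem 1.13]{KL} that a Morita equivalence, or a stable equivalence of Morita type, lifts from $k$ to $W$ if it has an endopermutation source. Rickard \cite[Theorem 5.2]{Ri3} had earlier lifted splendid equivalences. Both results depend on a knowledge of the sources, and an abstract equivalence of $k$-algebras comes with no such information. Our main result needs none.

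\begin{thm}\label{thm:main}
Let $G$ and $H$ be finite groups, $b$ a block of $G$ with a nontrivial elementary abelian defect group, and $c$ a block of $H$. Let $X$ be one of the following:
\begin{enumerate}[\rm(a)]
\item a $(kGb,kHc)$-bimodule inducing a Morita equivalence;
\item a $(kGb,kHc)$-bimodule inducing a stable equivalence of Morita type;
\item a two-sided tilting complex of $(kGb,kHc)$-bimodules.
\end{enumerate}
Then there are $\alpha\in\Aut^0(kGb)$ and an equivalence $\tilde X$ of the same kind between $WGb$ and $WHc$ whose reduction modulo $p$ is isomorphic to the twist ${}_\alpha X$.
\end{thm}

In case (c) the isomorphism is taken in the derived category. The twist by $\alpha$ does not change the isomorphism classes of simple modules, and it cannot be omitted (Example \ref{ex:twist}).

\begin{cor}\label{cor:rings}
Let $b$ and $c$ be as in Theorem \ref{thm:main}, and let $\CO$ be a complete discrete valuation ring of characteristic zero with residue field $k$. If the two blocks are Morita equivalent over one of the rings $k$, $W$, $\CO$, then they are Morita equivalent over all three. The same holds for stable equivalences of Morita type and for derived equivalences.
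\end{cor}

Thus for these blocks the derived equivalence predicted by Brou\'e's abelian defect group conjecture exists over $W$ as soon as it exists over $k$. Moreover, the hypothesis of \cite[Theorem 1.6]{KL} can be replaced by one in characteristic $p$.

\begin{cor}\label{cor:characters}
Let $b$ and $c$ be as in Theorem \ref{thm:main}. If $kGb$ and $kHc$ are derived equivalent, then there is a perfect isometry between $b$ and $c$ which commutes with all Galois automorphisms fixing the $p'$-roots of unity. In particular, it preserves $p$-rationality. If $kGb$ and $kHc$ are Morita equivalent, then $b$ and $c$ have the same decomposition matrix, up to the order of rows and columns.
\end{cor}

We deduce Theorem \ref{thm:main} from a statement about a single block.

\begin{defi}
A \emph{lift} of a finite-dimensional $k$-algebra $A$ is a $W$-algebra $\Lambda$, free of finite rank over $W$, together with an isomorphism $\Lambda/p\Lambda\cong A$. For a finitely generated $A$-module $U$ we denote by $o_\Lambda(U)\in\Ext^2_A(U,U)$ the obstruction to lifting $U$ to $\Lambda/p^2\Lambda$ (see Section \ref{sec:lifts}). We call $\Lambda$ \emph{admissible} if
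\begin{enumerate}[(i)]
\item $p\cdot\HH^n(\Lambda)=0$ for all $n>0$, and
\item $o_\Lambda(U)$ is nilpotent in $\Ext^*_A(U,U)$ for all $U$.
\end{enumerate}
\end{defi}

\begin{thm}\label{thm:unique}
Let $b$ be a block of $G$ with an elementary abelian defect group. Then $WGb$ is an admissible lift of $kGb$. For any admissible lift $\Lambda$ of $kGb$ there is a $W$-algebra isomorphism $WGb\cong\Lambda$ whose reduction modulo $p$ lies in $\Aut^0(kGb)$.
\end{thm}

\begin{rem}
Unique lifting theorems were obtained by Eisele for blocks with dihedral defect groups \cite{Ei1} and for $\mathrm{SL}_2(p^f)$ in defining characteristic \cite{Ei2}, and we follow him in transporting lifts along equivalences. Those results use explicit descriptions of the basic algebras, which are not available here. The integral form of Donovan's conjecture in \cite{OA} shows that a Morita equivalence class of blocks over $k$ splits into finitely many classes over $W$; it does not say that there is only one. As far as we know, Corollary \ref{cor:rings} is new already for the defect group $C_p\times C_p$. We use neither the classification of finite simple groups nor that of endopermutation modules.
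\end{rem}

\begin{rem}
Corollary \ref{cor:rings} cannot hold for all primes and all defect groups. There are nonisomorphic $2$-groups with isomorphic group algebras in characteristic $2$ \cite{GMR}, while a $p$-group is determined by its $p$-adic group algebra \cite{RS}. It also fails over finite fields (Example \ref{ex:finite}). One would like to have it for all abelian defect groups and all primes. We have not been able to decide this: our proof requires $p$ to be odd and the defect group to have exponent $p$ (see Example \ref{ex:exponent}).
\end{rem}

Section \ref{sec:HH} puts a second grading on the Hochschild cohomology of the block. In Section \ref{sec:lifts} we use it to show that, modulo $p^2$, all admissible lifts lie in one affine space. Section \ref{sec:der} produces enough automorphisms for each of these lifts to have a dense orbit in that space. Two dense orbits must meet, as in the proof of Lang's theorem, and this gives Theorem \ref{thm:unique} in Section \ref{sec:unique}. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:equiv}, and Section \ref{sec:ex} contains the examples.

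\begin{Notation}
We choose signs so that the Hochschild differential of an algebra with multiplication $m$ is the Gerstenhaber bracket $[m,-]$. Other conventions differ by signs which depend only on the parities of the degrees and play no role below.

A lift $\Lambda$ of $A$ has a Bockstein operator $\beta_\Lambda:\HH^n(A)\to\HH^{n+1}(A)$, obtained by lifting a cocycle, applying the differential of $\Lambda$ and dividing by $p$. It has square zero and is a derivation for the cup product and for the bracket. If $\Lambda$ satisfies (i), then the long exact sequence for multiplication by $p$ gives
\begin{equation}\label{eq:exact}
\ker\beta_\Lambda=\operatorname{im}\beta_\Lambda\quad\text{in all positive degrees.}
\end{equation}
For group algebras over $W$ and their direct factors we write $\beta$ instead of $\beta_\Lambda$. The $p$-part of a group element $g$ is denoted by $g_p$.
\end{Notation}

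%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On Hochschild cohomology and Brauer homomorphisms}\label{sec:HH}

Call a central idempotent $e$ of $kG$ \emph{elementary} if all blocks of $kGe$ have elementary abelian defect groups. We fix such an $e$ in this section, and use the same letter for its lift to $WG$. For an abelian $p$-subgroup $Q$, the idempotent $\Br_Q(e)$ of $kC_G(Q)$ is again elementary, and it is zero unless $Q$ is elementary abelian.

Part (b) of the first lemma belongs to K\"ulshammer's theory of power maps \cite{Ku}; we include a proof.

\begin{lem}\label{lem:centre}
Let $z=\sum_g z_g\,g\in Z(kGe)$.
\begin{enumerate}[\rm(a)]
\item If $z_g\neq0$, then $g_p$ lies in a defect group of a block of $kGe$.
\item If $z$ is nilpotent, then $z^p=0$. Hence $z^p$ is in any case a linear combination of block idempotents.
\end{enumerate}
\end{lem}

\begin{proof}
The characters of a block vanish on the elements whose $p$-part lies in no defect group. Since $Z(WG)$ maps onto $Z(kG)$, this proves (a). It also shows that an elementary idempotent annihilates the class sums of $p$-elements of order at least $p^2$.

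Let $q>1$ be a power of $p$, let $g\in G$ and $u=g_p$, and choose $j$ with $g^{1+qj}=u$. The coefficient $(z^q)_g$ is the sum of the products $z_{x_1}\cdots z_{x_q}$ over all tuples with $x_1\cdots x_q=g$. The permutation
$$r(x_1,\dots,x_q)=(x_2,\dots,x_q,g^{-1}x_1g)$$
of these tuples preserves the products. The $q$-th power of $r^{1+qj}$ is conjugation by $u^{-1}$, so $r^{1+qj}$ has $p$-power order. Its fixed points are the tuples with $x_{i+1}=g^jx_ig^{-j}$ and $(x_1g^j)^q=u$. Therefore
$$(z^q)_g=\big((\Omega_{q,u}\,z)_{g^{-j}}\big)^q,\qquad\text{where }\ \Omega_{q,u}=\sum_{v^q=u}v^{-1}.$$

If $u\ne1$, then we may replace $z$ by $\Br_{\langle u\rangle}(z)$ on the right side. As $\Omega_{q,u}$ is a sum of class sums of $C_G(u)$ consisting of $p$-elements of order at least $p^2$, we get $(z^q)_g=0$.

For $u=1$, note that $\Omega_{q,1}z=\Omega_{p,1}z$ for all $q$. If $z$ is nilpotent, then taking $q$ large shows that no $p$-regular element occurs in $\Omega_{p,1}z$. Taking $q=p$ now gives $z^p=0$.
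\end{proof}

We identify the algebra $\HH^*(kG)$ with $H^*(G,kG)$, where $G$ acts by conjugation \cite{SW}. A class $y$ has components $y_g\in H^*(C_G(g),k)$, obtained by restricting to $C_G(g)$ and taking the coefficient of $g$. By \cite{Tr,Me} there is an operator $\Delta$ of degree $-1$ with
\begin{equation}\label{eq:BV}
[x,y]=\pm\big(\Delta(xy)-\Delta(x)y-(-1)^{|x|}x\Delta(y)\big).
\end{equation}
Both $\Delta$ and $\beta$ are computed block by block.

We use the following description of $\Delta$ from \cite[Theorem 1.1]{BKL}. We have $(\Delta y)_g=\Delta_g(y_g)$. Here, for a central element $g$ of a finite group $C$, the operator $\Delta_g$ is a derivation of $H^*(C,k)$ which is additive in $g$ and commutes with restriction to subgroups containing $g$. It is evaluation at $g$ on $H^1(C,k)=\Hom(C,k)$, and it vanishes on the image of $H^2(C,\Z)$. Additivity gives $\Delta_g=\Delta_{g_p}$.

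Let $Q$ be an elementary abelian $p$-subgroup of $G$. Since $p$ is odd, we have
$$H^*(Q,k)=E(Q)\otimes S(Q),$$
where $E(Q)$ is the exterior algebra on $H^1(Q,k)$ and $S(Q)$ is the polynomial algebra on $\beta H^1(Q,k)$. We give $E^i(Q)\otimes S^j(Q)$ the \emph{bidegree} $(i,j)$, and call $i$ the \emph{exterior degree}; the cohomological degree is $i+2j$. Restriction and conjugation preserve bidegrees. The operators $\beta$ and $\Delta_u$, for $u\in Q$, are $S(Q)$-linear of bidegrees $(-1,1)$ and $(-1,0)$. Define
$$\rho_Q:\HH^*(kG)\to Z(kC_G(Q))\otimes H^*(Q,k),\qquad
\rho_Q(y)=\sum_{g\in C_G(Q)}g\otimes\res_Q(y_g).$$
Maps of this kind appear in the stratification of Hochschild cohomology in \cite{PW}.

\begin{lem}\label{lem:rho}\
\begin{enumerate}[\rm(a)]
\item The map $\rho_Q$ is an algebra homomorphism which extends $\Br_Q$ and commutes with $\beta$.
\item The maps $\rho_Q$ are jointly injective on $\HH^*(kGe)$.
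\item We have $p\cdot\HH^n(WGe)=0$ for $n>0$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\rho_Q$ is restriction to $Q$ followed by the projection of $H^*(Q,kG)$ onto its subalgebra $H^*(Q,kC_G(Q))$. For $R<Q$ the transfer $H^*(R,k)\to H^*(Q,k)$ is zero. Hence the kernel of the projection is the sum of the transfers from proper subgroups, which is an ideal. This proves (a).

For (b) and (c) we may assume that $e$ is a block, with defect group $P$. Since $e$ is a relative trace from $P$, restriction to $P$ is injective on $\HH^*(kGe)$ and on $\HH^*(WGe)$. By Shapiro's lemma, $\res_P(y)$ is determined by the classes $\res_{C_P(g)}(y_g)$, which gives (b). Likewise $H^n(P,WG)$ is a direct sum of groups $H^n(C_P(g),W)$, and these are annihilated by $p$ for $n>0$.
\end{proof}

For elementary abelian $Q$ and $R$, $g\in C_G(Q)$ and $\zeta\in H^*(Q,k)$, the Mackey formula gives
\begin{equation}\label{eq:mackey}
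\rho_R\big(\tr_Q^G(g\otimes\zeta)\big)=\sum_{xQ\in G/Q,\ R\le{}^xQ}{}^xg\otimes\res_R({}^x\zeta).
\end{equation}
Let $\HH^{i,j}=\HH^{i,j}(kGe)$ be the space of all $y\in\HH^*(kGe)$ such that $\rho_Q(y)$ has bidegree $(i,j)$ for every $Q$.

\begin{lem}\label{lem:bigrading}
The algebra $\HH^*(kGe)$ is bigraded by the spaces $\HH^{i,j}$. The operator $\beta$ has bidegree $(-1,1)$, while $\Delta$ and the bracket have bidegree $(-1,0)$.
\end{lem}

\begin{proof}
Every class in a block is a transfer from a defect group. By Shapiro's lemma, $\HH^*(kGe)$ is therefore spanned by the classes $e\cdot\tr_Q^G(g\otimes\zeta)$ with $Q$ elementary abelian and $\zeta$ bihomogeneous. These are bihomogeneous by \eqref{eq:mackey}. The first assertion, and the one on $\beta$, now follow from Lemma \ref{lem:rho}.

Let $y\in\HH^*(kGe)$, $g\in C_G(Q)$ and $R=Q\langle g_p\rangle$. If $R$ is not elementary abelian, then $g$ does not occur in $\rho_Q(\Delta y)$, by Lemma \ref{lem:centre}(a) applied to $C_G(Q)$. If $R$ is elementary abelian, then the coefficient of $g$ in $\rho_Q(\Delta y)$ is
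\begin{equation}\label{eq:delta}
\res^R_Q\,\Delta_{g_p}\big(\res_R(y_g)\big),
\end{equation}
and $\res_R(y_g)$ is a coefficient of $\rho_R(y)$. Thus $\Delta$ has bidegree $(-1,0)$, and so has the bracket by \eqref{eq:BV}.
\end{proof}

In particular $\HH^1=\HH^{1,0}$ and $\HH^2=\HH^{0,1}\oplus\HH^{2,0}$.

For $u\in G$ of order $p$, let $\zeta_u\in H^1(\langle u\rangle,k)$ send $u$ to $1$. For $y$ of degree $1$ or $2$ define $\lambda_u(y)\in Z(kC_G(u)\Br_{\langle u\rangle}(e))$ by writing $\rho_{\langle u\rangle}(y)$ as $\lambda_u(y)\otimes\zeta_u$ or $\lambda_u(y)\otimes\beta\zeta_u$, respectively. Set
\begin{align*}
\fn&=\{\delta\in\HH^{1,0}\ :\ \lambda_u(\delta)\text{ is nilpotent for all }u\},\\
\CN&=\{\xi\in\HH^{0,1}\ :\ \lambda_u(\xi)\text{ is nilpotent for all }u\}.
\end{align*}
These are linear subspaces.

\begin{lem}\label{lem:low}
The maps $\lambda_u$ are jointly injective on $\HH^{1,0}$ and on $\HH^{0,1}$. The kernel of $\beta$ on $\HH^2$ is $\HH^{0,1}$, and $\beta$ induces isomorphisms $\HH^{1,0}\cong\HH^{0,1}$ and $\fn\cong\CN$.
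\end{lem}

\begin{proof}
Elements of $E^1(Q)$ and of $S^1(Q)$ are detected on cyclic subgroups, so the first assertion follows from Lemma \ref{lem:rho}(b). Since $\lambda_u(\beta\delta)=\lambda_u(\delta)$, the map $\beta$ is injective on $\HH^1$. For reasons of bidegree, $\beta(\HH^1)\subseteq\HH^{0,1}\subseteq\ker\beta$. The rest follows from \eqref{eq:exact} and Lemma \ref{lem:rho}(c).
\end{proof}

We regard $H^*(G,k)$ as a subalgebra of $\HH^*(kG)$. If $x\in H^*(G,k)$ has even degree, then $\res_Q(x)^p\in S(Q)$, and so $ex^p$ has exterior degree zero.

\begin{pro}\label{pro:injective}
Let $\xi\in\HH^{0,1}$ and $\partial=\beta+[\xi,-]$. Suppose that $ex^p$ lies in the image of $\partial$ for every $x\in H^*(G,k)$ of positive even degree. Then $\partial$ is injective on $\HH^{i,0}$ for all $i\geq1$.
\end{pro}

\begin{proof}
The operator $\partial$ is a derivation of bidegree $(-1,1)$. It has square zero, because $\beta\xi$ and $[\xi,\xi]$ have negative exterior degree and hence vanish. Suppose that $0\neq y\in\HH^{i,0}$ and $\partial y=0$, where $i\geq 1$. Choose $Q$ maximal with $\rho_Q(y)\ne0$.

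We first reduce to the case in which $Q$ is central. Set $C=C_G(Q)$ and $f=\Br_Q(e)$. Let $\theta:\HH^*(kGe)\to\HH^*(kCf)$ be given by restricting to $C$, projecting $kG$ onto $kC$ and multiplying by $f$. This map commutes with $\beta$. It commutes with $\Delta$ because $g\in C_C(g)$ for all $g\in C$. For an elementary abelian subgroup $R$ of $C$ we have
$$\rho_R\circ\theta=(1\otimes\res^{RQ}_R)\circ\rho_{RQ}.$$
By Lemma \ref{lem:rho}, $\theta$ is therefore a homomorphism of bigraded algebras, and by \eqref{eq:BV} it preserves the bracket. Hence $\theta\partial=\partial_C\theta$, where $\partial_C=\beta+[\theta(\xi),-]$ is again a derivation of square zero.

Let $I$ be the set of classes in $\HH^*(kCf)$ annihilated by $\rho_R$ for all $R>Q$. This is an ideal which is stable under $\beta$. It is stable under $\Delta$ by \eqref{eq:delta}, and hence under $\partial_C$. It contains $\theta(y)$, and $\theta(y)\neq0$. Let $M$ be the set of those $z\in Z(kCf)$ such that $Q$ is a Sylow $p$-subgroup of $C_C(g)$ for every $g$ occurring in $z$. We claim that
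$$\rho_Q: I\to M\otimes E(Q)\otimes S(Q)$$
is a well-defined isomorphism.

Suppose that $g\in C$ centralises a subgroup $R\le C$ containing $Q$ with index $p$. If $R$ is elementary abelian, then $g$ does not occur in $\rho_Q(I)$, since $\rho_R(I)=0$. Otherwise $\Br_R(f)=0$, with the same conclusion. So the map is well-defined. It is injective by Lemma \ref{lem:rho}(b), because $\rho_R$ factors through $\rho_{RQ}$ for every elementary abelian $R\le C$. Finally, an element $z\in M$ has the form $\sum_g a_g\Tr_Q^C(g)$ with $a_g\in k$. By \eqref{eq:mackey}, the class $f\sum_g a_g\tr_Q^C(g\otimes\zeta)$ lies in $I$ and maps to $z\otimes\zeta$. This proves the claim.

Under this isomorphism $\beta$ is $S(Q)$-linear, and so is multiplication by any element of $\HH^*(kCf)$. If $g$ occurs in an element of $M$, then $g_p\in Q$, so $\Delta$ is $S(Q)$-linear on $I$ by \eqref{eq:delta}. Hence $\partial_C$ is $S(Q)$-linear. With $r$ the rank of $Q$, it turns $I$ into a complex
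$$0\to F_r\to\cdots\to F_1\to F_0,\qquad F_j=M\otimes E^j(Q)\otimes S(Q),$$
of finitely generated graded free modules over a polynomial ring in $r$ variables.

For $x$ as in the statement, $\theta(ex^p)$ is a boundary in $\HH^*(kCf)$, and it acts on $I$ as $\res_Q(x)^p$. Thus $\res_Q(x)^p$ annihilates the homology of $I$. By the Evens--Venkov theorem these elements generate an ideal of finite codimension in $S(Q)$, so the homology has finite length. The acyclicity lemma \cite[I.1.8]{PS} says that a complex of finitely generated free modules of length $r$ over a local ring of depth $r$, with homology of finite length, is exact in positive degrees. Applying this at the irrelevant ideal of $S(Q)$, we see that the cycle $\theta(y)\in F_i$ is a boundary. But boundaries have positive degree in $S(Q)$, whereas $\theta(y)$ is nonzero of degree zero. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
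\section{Lifts modulo $p^2$}\label{sec:lifts}

We recall the construction of $o_\Lambda$, which goes back to Eisenbud \cite{Eb}. Let $\Lambda$ be a lift of $A$. Represent $U\in D^b(A)$ by a right bounded complex of finitely generated projective modules. Lift its terms to projective $\Lambda$-modules, and its differential to a homomorphism $\tilde d$. The reduction of $\tilde d^{\,2}/p$ is a chain map, whose class is $o_\Lambda(U):U\to U[2]$. This class is independent of the choices, natural in $U$, and compatible with shifts.

Naturality implies that the objects $U$ for which $o_\Lambda(U)$ is nilpotent form a thick subcategory of $D^b(A)$. So if (ii) holds, then it holds for all objects of $D^b(A)$.

\begin{lem}\label{lem:blockadm}
If $b$ has an elementary abelian defect group, then $WGb$ is admissible.
\end{lem}

\begin{proof}
Condition (i) is Lemma \ref{lem:rho}(c). Let $T$ be a Sylow $p$-subgroup of $G$. A $kGb$-module $U$ is a summand of $b\,\Ind_T^G(U)$, and this module has a filtration with quotients $b\,\Ind_T^G(k)$. The latter lifts to $WGb$, so its obstruction is zero. This proves (ii).
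\end{proof}

From here to the end of Section \ref{sec:unique}, $b$ is a block with an elementary abelian defect group and $A=kGb$. We use the language of Gerstenhaber's deformation theory \cite{Ge}. Let $L$ be the $W$-module underlying $WGb$, let $m$ be its multiplication, and set $d=[m,-]$. For a multiplication $\mu$ on $L$ and $\gamma\in\GL(L)$ we write $\mu^\gamma=\gamma^{-1}\circ\mu\circ(\gamma\otimes\gamma)$.

Every lift of $A$ has the form $\Lambda=(L,m')$ with $m'=m+p\nu$. Associativity means that $d\nu=-\frac p2[\nu,\nu]$. Hence $\nu$ reduces to a cocycle, and its class $\xi(m')\in\HH^2(A)$ satisfies, with $\xi=\xi(m')$,
\begin{equation}\label{eq:MC}
\beta\xi+\tfrac12[\xi,\xi]=0,\qquad \beta_\Lambda=\beta+[\xi,-].
\end{equation}

\begin{pro}\label{pro:affine}
If $\Lambda=(L,m')$ is admissible, then $\xi(m')\in\CN$, and $\beta_\Lambda$ is injective on $\HH^1(A)$.
\end{pro}

\begin{proof}
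Write $\xi=\xi(m')=\xi_0+\pi$ with $\xi_0\in\HH^{0,1}$ and $\pi\in\HH^{2,0}$, and set $\partial=\beta+[\xi_0,-]$. Then $\beta_\Lambda=\partial+[\pi,-]$. The first summand lowers the exterior degree by one, and the second raises it by one.

Let $x\in H^*(G,k)$ have positive even degree. The derivation $\beta_\Lambda$ annihilates the $p$-th power $bx^p$, so $bx^p=\beta_\Lambda(y)$ for some $y$, by \eqref{eq:exact}. Comparing components of exterior degree zero gives $bx^p=\partial(y_1)$, where $y_1$ is the component of $y$ of exterior degree one. Thus Proposition \ref{pro:injective} applies to $\partial$. The component of bidegree $(1,1)$ of the first equation in \eqref{eq:MC} reads $\partial\pi=0$. Hence $\pi=0$, and $\beta_\Lambda=\partial$ is injective on $\HH^1(A)$.

It remains to show that $\xi$ is nilpotent, for then so are all $\lambda_u(\xi)$. Let $U$ be an $A$-module. Lift $U$ to a free $W$-module $\tilde U$, and the action of $A$ to a bilinear map $L\times\tilde U\to\tilde U$. Computing with the bar resolution, we see that $o_\Lambda(U)$ is represented, up to sign, by the cocycle
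$$(a,a',x)\mapsto\big(m'(a,a')\cdot x-a\cdot(a'\cdot x)\big)/p.$$
Therefore $o_\Lambda(U)-o_{WGb}(U)=\pm\xi_U$, where $\xi_U$ is the image of $\xi$ in $\Ext^2_A(U,U)$. Both obstructions are nilpotent, and $\xi_U$ is central in $\Ext^*_A(U,U)$. So $\xi_U$ is nilpotent.

Take $U=A/J$, where $J=J(A)$. Since $A/J$ is a bimodule summand of $\End_k(U)$, some power of $\xi$ maps to zero in $H^*(A,A/J)$, and hence comes from $H^*(A,J)$. As $J$ is nilpotent, so is $\xi$.
\end{proof}

The next lemma is a sharpened form, in our situation, of the approximation argument familiar from Maranda's theorem.

\begin{lem}\label{lem:newton}
Let $m'$ be an associative multiplication on $L$ with $m'\equiv m\bmod p^2$. Then $m'=m^\gamma$ for some $\gamma\in\GL(L)$ with $\gamma\equiv1\bmod p$.
\end{lem}

\begin{proof}
Suppose that $m'=m+p^n\nu$ with $n\geq2$. Then $d\nu=-\frac{p^n}2[\nu,\nu]$ is divisible by $p^2$, so the class of $\nu$ in $\HH^2(A)$ is annihilated by $\beta$. By \eqref{eq:exact} there is $D\in\End_W(L)$ with $dD\equiv p\nu\bmod p^2$. Since $p$ is odd, $\gamma_n=\exp(p^{n-1}D)$ converges and is congruent to $1$ modulo $p^{n-1}$. We have
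$$m^{\gamma_n}=m+\sum_{j\geq1}\frac{p^{j(n-1)}}{j!}\,[\cdots[[m,D],D]\cdots,D],$$
with $j$ brackets in the $j$-th term. Now $[m,D]=dD$ is divisible by $p$, and $p^{j(n-1)}/j!$ is divisible by $p^n$ for $j\geq2$. Hence $m^{\gamma_n}\equiv m'\bmod p^{n+1}$. Replace $m'$ by its transform under $\gamma_n^{-1}$ and repeat. The product of the $\gamma_n$ converges, and the result follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On integrable derivations}\label{sec:der}

The group scheme of automorphisms of $A$ need not be reduced, so not every derivation is tangent to $\Aut^0(A)$. We show that those with class in $\fn$ are.

Let $n\geq2$, and let $\varphi$ be an automorphism of the $k[t]/(t^n)$-algebra $A[t]/(t^n)$ with $\varphi\equiv1\bmod t$. Lift $\varphi$ to a linear automorphism $\hat\varphi$ of $A[t]/(t^{n+1})$. Then
$$\hat\varphi(x)\hat\varphi(y)-\hat\varphi(xy)=t^n\omega(x,y)$$
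for a cocycle $\omega$. Its class $\omega(\varphi)\in\HH^2(A)$ is the obstruction to lifting $\varphi$ to an algebra automorphism. It is additive with respect to composition, and it is zero on inner automorphisms.

\begin{lem}\label{lem:obstruction}
Write $\varphi\equiv1+t\delta\bmod t^2$, and let $u\in G$ have order $p$.
\begin{enumerate}[\rm(a)]
\item We have $\omega(\varphi)\in\HH^{0,1}$.
\item The element $\lambda_u(\omega(\varphi))$ is a linear combination of block idempotents of $kC_G(u)$. It is zero if $p\nmid n$, and it equals $\lambda_u(\delta)^p$, up to a universal sign, if $n=p$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Lift $\hat\varphi$ to a linear automorphism $\gamma$ of $L[t]/(t^{n+1})$ with $\gamma\equiv1\bmod t$. Then $m^\gamma=m+t^n\tilde\omega+pt\nu$, where $\tilde\omega$ lifts $\omega$ and $\nu$ is a cochain with coefficients in $W[t]/(t^{n+1})$. The associativity of $m^\gamma$ gives
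$$t^n\,d\tilde\omega+pt\,d\nu\equiv0\bmod p^2.$$
Comparing coefficients of $t^n$ shows that $\beta(\omega(\varphi))=0$. Now apply Lemma \ref{lem:low}.

(b) Extend $\varphi$ to $kG[t]/(t^n)$ by the identity on the other blocks. Set $C=C_G(u)$ and write $kG=kC\oplus Y$, where $Y$ is spanned by $G\setminus C$. This is a decomposition of $(kC,kC)$-bimodules, and $Y$ is a free $k\langle u\rangle$-module under conjugation.

We claim that, after composing $\varphi$ with an inner automorphism, $\varphi(u)$ has all its coefficients in $kC$. Suppose that
$$\varphi(u)\equiv(w+t^jy)u\bmod t^{j+1},$$
where $1\le j<n$, $w\in1+tkC[t]$ and $y\in Y$. The component in $Y$ of the equation $\varphi(u)^p=1$ gives $\Tr_1^{\langle u\rangle}(y)=0$. So $y={}^ux-x$ for some $x\in Y$, and conjugation by $1+t^jx$ removes the term $t^jy$. The claim follows by induction on $j$.

So let $\varphi(u)=wu$, where $w=1+w_1t+\dots+w_{n-1}t^{n-1}$ with $w_j\in kC$. For $g\in C$ the element $\varphi(g)$ commutes with $\varphi(u)$, and hence so does its projection to $kC[t]/(t^n)$. These projections are congruent to the elements $g$ modulo $t$, so they span $kC[t]/(t^n)$ over $k[t]$. Thus all $w_j$ lie in $Z(kC)$. By definition $w_1=\lambda_u(\delta)$.

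The restriction of $\omega(\varphi)$ to $H^2(\langle u\rangle,kG)$ is the obstruction to lifting $wu$ to an element of order $p$ modulo $t^{n+1}$. Under the periodicity isomorphism $H^2(\langle u\rangle,kG)\cong kC$, it is the coefficient of $t^n$ in
$$(wu)^p=1+\sum_j w_j^p\,t^{pj}.$$
Hence $\lambda_u(\omega(\varphi))$ is zero if $p\nmid n$, and equals $\pm\Br_{\langle u\rangle}(b)\,w_{n/p}^p$ otherwise. The result follows from Lemma \ref{lem:centre}(b).
\end{proof}

\begin{pro}\label{pro:integrable}
Let $\delta$ be a derivation of $A$ whose class lies in $\fn$. Then there is a $k[[t]]$-algebra automorphism of $A[[t]]$ which is congruent to $1+t\delta$ modulo $t^2$. In particular, $\delta$ is tangent to $\Aut^0(A)$.
\end{pro}

\begin{proof}
Let $\mathcal S$ be the space of all $\omega\in\HH^{0,1}$ such that each $\lambda_u(\omega)$ is a linear combination of block idempotents. By Lemma \ref{lem:obstruction}, all obstructions lie in $\mathcal S$. By Lemma \ref{lem:low} we have $\mathcal S\cap\CN=0$, and hence $\dim\mathcal S\le\dim\HH^1(A)/\fn$.

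For any derivation $\eta$, the truncated exponential $\sum_{i<p}t^i\eta^i/i!$ is an automorphism modulo $t^p$. Its obstruction $\Phi(\eta)$ satisfies $\lambda_u(\Phi(\eta))=\pm\lambda_u(\eta)^p$. By Lemmas \ref{lem:centre}(b) and \ref{lem:low}, $\Phi$ induces an injective $p$-semilinear map $\HH^1(A)/\fn\to\mathcal S$. As $k$ is perfect, this map is surjective.

Suppose now that $\varphi$ is an automorphism modulo $t^n$ with $\varphi\equiv1+t\delta\bmod t^2$. If $p\nmid n$, or if $n=p$, then $\omega(\varphi)=0$ by Lemmas \ref{lem:obstruction} and \ref{lem:low}; in the second case we use that $\lambda_u(\delta)^p=0$.

Otherwise $n=pj$ with $j\geq2$. Choose $\eta$ with $\Phi(\eta)=-\omega(\varphi)$. Then $\psi=\sum_{i<p}t^{ij}\eta^i/i!$ is an automorphism modulo $t^n$ with obstruction $\Phi(\eta)$. So $\varphi\psi$ lifts modulo $t^{n+1}$, and it agrees with $\varphi$ modulo $t^j$.

Starting from $1+t\delta$, we obtain a sequence of automorphisms in which the step from $n$ to $n+1$ changes nothing below degree $\max(2,n/p)$. Its limit is the required automorphism. Since $k[[t]]$ is reduced, this is a $k[[t]]$-point of $\Aut^0(A)$.
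\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniqueness of admissible lifts}\label{sec:unique}

Let $\Lambda=(L,m')$ be an admissible lift of $A$. For $\alpha\in\Aut^0(A)$, choose a lift $\gamma\in\GL(L)$ of $\alpha$. Then $(L,m'^{\,\gamma})$ is again a lift of $A$. It is admissible, being isomorphic to $\Lambda$. Replacing $\gamma$ by $\gamma(1+pD)$ changes $m'^{\,\gamma}$ by $p\,dD$ modulo $p^2$. Hence Proposition \ref{pro:affine} yields a well-defined map
$$F_\Lambda:\Aut^0(A)\to\CN,\qquad F_\Lambda(\alpha)=\xi(m'^{\,\gamma}).$$

\begin{lem}\label{lem:dense}
The image of $F_\Lambda$ contains a nonempty Zariski open subset of $\CN$.
\end{lem}

\begin{proof}
Let $V$ be an affine open neighbourhood of $1$ in the smooth irreducible variety $\Aut^0(A)$. Lift $V$ to a smooth affine scheme $\tilde V$ over $W/p^2W$, and lift the point $1$ to a point $\tilde1$ of $\tilde V$. Lifting matrix entries, we lift the inclusion $V\subseteq\GL(A)$ to a morphism $\gamma:\tilde V\to\GL(L/p^2L)$ with $\gamma(\tilde1)=1$.

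Then $(m'^{\,\gamma}-m)/p$ is a cocycle whose coefficients are regular functions on $V$. Since every point of $V$ lifts to $\tilde V$, its class at $\alpha\in V$ is $F_\Lambda(\alpha)$. Thus $F_\Lambda:V\to\CN$ is a morphism of varieties.

Let $\delta$ be a tangent vector of $V$ at $1$. By smoothness it lifts to a tangent vector of $\tilde V$ at $\tilde1$, along which $\gamma$ takes the value $1+tD$ for some lift $D$ of $\delta$. Since
$$m'^{\,1+tD}\equiv m'+t[m',D]\bmod t^2,$$
the differential of $F_\Lambda$ at $1$ sends $\delta$ to $\beta_\Lambda(\delta)$.

By Proposition \ref{pro:integrable}, the image of this differential contains $\beta_\Lambda(\fn)$. By Proposition \ref{pro:affine} and Lemma \ref{lem:low}, this space has dimension $\dim\fn=\dim\CN$. So the differential is surjective, and $F_\Lambda$ is dominant. The result follows from Chevalley's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
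The first statement is Lemma \ref{lem:blockadm}. Let $\Lambda=(L,m')$ be admissible. By Lemma \ref{lem:dense}, the images of $F_\Lambda$ and $F_{WGb}$ intersect. So there are $\gamma_1,\gamma_2\in\GL(L)$, reducing to elements of $\Aut^0(A)$, such that $\xi(m'^{\,\gamma_1})=\xi(m^{\gamma_2})$. After multiplying $\gamma_1$ by a suitable element $1+pD$, we have $m'^{\,\gamma_1}\equiv m^{\gamma_2}\bmod p^2$.

By Lemma \ref{lem:newton}, there is $\gamma\equiv1\bmod p$ with $m'^{\,\gamma_1\gamma_2^{-1}}=m^\gamma$. Then $\gamma_1\gamma_2^{-1}\gamma^{-1}$ is an algebra isomorphism $WGb\to\Lambda$, and its reduction lies in $\Aut^0(A)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lifting of equivalences}\label{sec:equiv}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $A=kGb$, $B=kHc$ and $\tilde B=WHc$. In each case $A$ and $B$ are stably equivalent of Morita type; in case (c) this is due to Rickard \cite{Ri2}. The order of a defect group is the exponent of the cokernel of the Cartan matrix, and its $p$-rank is the maximal complexity of a module in the block. Both numbers are invariant under such equivalences. Hence $c$ has a nontrivial elementary abelian defect group, and $\tilde B$ is admissible by Lemma \ref{lem:blockadm}.

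We shall construct an admissible lift $\Lambda$ of $A$ and a $(\Lambda,\tilde B)$-bimodule, or complex, $\tilde X$ lifting $X$. We use the following observation. Let $\tilde X$ be a right bounded complex of $(\Lambda,\tilde B)$-bimodules which are finitely generated projective on both sides, and let $X$ be its reduction. If $(\tilde F,\tilde d)$ is used to compute $o_{\tilde B}(V)$, then $\tilde X\otimes_{\tilde B}\tilde F$ can be used for $X\otimes_BV$. Therefore
\begin{equation}\label{eq:transport}
o_\Lambda(X\otimes_BV)=X\otimes_Bo_{\tilde B}(V).
\end{equation}
In all three cases every $A$-module is a summand of some $X\otimes_BV$ with $V\in D^b(B)$. So condition (ii) for $\Lambda$ will be automatic, and we only need to check (i).

In case (c), $X$ is a tilting complex of right $B$-modules with endomorphism algebra $A$. By \cite{Ri1} it lifts to a tilting complex over $\tilde B$ whose endomorphism algebra $\Lambda$ is a lift of $A$. By \cite{Ri2} this comes from a two-sided tilting complex $\tilde X$, whose terms we may take to be projective on both sides. The reduction of $\tilde X$ and the complex $X$ have isomorphic restrictions to $B$, so they differ by an automorphism of $A$ \cite[Proposition 2.3]{RZ}. Absorbing this automorphism into the identification $\Lambda/p\Lambda\cong A$, we may assume that $\tilde X$ lifts $X$. Hochschild cohomology is a derived invariant \cite{Ri2}, so $\Lambda$ satisfies (i).

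In cases (a) and (b), lift $X$ to a projective right $\tilde B$-module $\tilde X$, and set $\Gamma=\End_{\tilde B^{\op}}(\tilde X)$. The structure map
$$A\to\Gamma/p\Gamma=\End_{B^{\op}}(X)\cong X\otimes_BX^\vee$$
is an adjunction unit, and so it is an isomorphism in the stable category of bimodules. As $A$ is an indecomposable nonprojective bimodule, this map is injective with a projective cokernel $Y$. Since $A$ is symmetric, $H^n(A,Y)=0$ for $n>0$.

Suppose that $A$ has been lifted to a subalgebra of $\Gamma/p^n\Gamma$ which is a direct summand as a $W$-module. Choose a direct summand of $\Gamma/p^{n+1}\Gamma$ lifting it. Its failure to be closed under multiplication is a $2$-cocycle of $A$ with values in $Y$. This is a coboundary, so the summand can be corrected to a subalgebra. Passing to the limit, we obtain a subalgebra $\Lambda$ of $\Gamma$ which is a direct summand and lifts $A$. It contains an idempotent congruent to $1$, and hence it contains $1$.

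Now $\tilde X$ is a $(\Lambda,\tilde B)$-bimodule lifting $X$. A lattice with projective reduction is projective. Hence $\tilde X$ is projective over $\Lambda$, and there are bimodule decompositions
\begin{equation}\label{eq:stable}
\End_{\tilde B^{\op}}(\tilde X)\cong\Lambda\oplus Y_1,\qquad
\End_\Lambda(\tilde X)^{\op}\cong\tilde B\oplus Y_2
\end{equation}
with $Y_1$ and $Y_2$ projective. Both are zero in case (a). The Hochschild cohomology with coefficients in $Y_1$ or $Y_2$ vanishes in positive degrees, by Nakayama's lemma, because it does so modulo $p$. For $n>0$ we get
$$\HH^n(\Lambda)\cong\Ext^n_{\Lambda\otimes_W\tilde B^{\op}}(\tilde X,\tilde X)\cong\HH^n(\tilde B),$$
so $\Lambda$ satisfies (i).

In all cases, Theorem \ref{thm:unique} provides an isomorphism $WGb\cong\Lambda$ whose reduction $\alpha$ lies in $\Aut^0(A)$. Restricting $\tilde X$ along it gives a $(WGb,WHc)$-bimodule, or complex, with reduction ${}_\alpha X$. In case (c) this is a two-sided tilting complex by construction. In cases (a) and (b) it induces an equivalence of the required kind by \eqref{eq:stable}, since both algebras are symmetric.
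\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rings}]
There are ring homomorphisms $W\to\CO\to k$, and each of the three kinds of equivalence is preserved by the corresponding changes of scalars. Theorem \ref{thm:main} leads from $k$ back to $W$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:characters}]
By Theorem \ref{thm:main}, the algebras $WGb$ and $WHc$ are derived equivalent. Hence there is a virtual Morita equivalence between them given by a virtual bimodule and its dual \cite[Remark 1.2]{KL}. By \cite[Remark 1.4, Theorem 1.6]{KL}, it induces a perfect isometry which commutes with the group denoted there by $\mathcal H_{n,k}$. As $k$ is algebraically closed, this group consists of the automorphisms of the $n$-th cyclotomic field which fix all its $p'$-roots of unity. The remaining assertions follow from \cite[Corollary 1.7, Theorem 3.4]{KL}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
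\section{Examples}\label{sec:ex}

\begin{exa}\label{ex:twist}
The algebra $kC_p\cong k[x]/(x^p)$ has infinitely many automorphisms, while $WC_p$, a commutative order in a separable algebra, has only finitely many. Both algebras are commutative and local, so their Morita self-equivalences are given by automorphisms. Thus most of them do not lift, and the twist in Theorem \ref{thm:main} is necessary.

Neither condition in the definition of an admissible lift can be dropped. The lift $W[x]/(x^p)$ satisfies (ii), since $k$ lifts to it. The lift $W[x]/(x^p+px+p)$ satisfies (i), since the derivative of its defining polynomial is $p$ times a unit. Neither is isomorphic to $WC_p$: the first is not reduced and the second is a domain.
\end{exa}

\begin{exa}\label{ex:finite}
Let $G=(C_p\times C_{p+1})\rtimes\langle s\rangle$ be dihedral of order $2p(p+1)$. Let $\lambda$ be a faithful linear character of $C_{p+1}$. Since $\lambda^p=\lambda^{-1}\neq\lambda$, the sum $b$ of the idempotents of $\lambda$ and $\lambda^{-1}$ lies in $\Z_pG$. We have
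$$\Z_pGb\cong W(\F_{p^2})C_p\rtimes\langle s\rangle\cong M_2(R).$$
Here $s$ acts on the coefficients as the Frobenius automorphism and on $C_p=\langle u\rangle$ by inversion, and $R$ is the ring of fixed points of $s$.

If $0\neq a\in\F_{p^2}$ satisfies $a^p=-a$, then $R/pR$ is generated by $a(u-u^{-1})$, and so it is isomorphic to $\F_pC_p$. Thus $\F_pGb$ is Morita equivalent to $\F_pC_p$. However, $\Q_p\otimes R$ is the product of $\Q_p$ and a field which contains no primitive $p$-th root of unity. So $\Z_pGb$ and $\Z_pC_p$ have nonisomorphic centres, and are not even derived equivalent.
\end{exa}

\begin{exa}\label{ex:exponent}
The lift $W[x]/(x^{p^2}+p^2x)$ of $kC_{p^2}$ satisfies (ii). It has the same Hochschild cohomology groups as $WC_{p^2}$, because in both cases the derivative of the defining polynomial is $p^2$ times a unit. The two lifts are not isomorphic, since the roots of $x^{p^2}+p^2x$ generate a tamely ramified extension. An extension of Theorem \ref{thm:unique} to abelian defect groups of larger exponent would therefore need finer invariants than the ones used here.
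\end{exa}

\end{document}
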